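\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Oh}{\widehat{\mathcal{O}}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Ht}{\widetilde{H}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\QQ}{\mathfrak{Q}}
\newcommand{\pa}{\partial}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Frac}{Frac}
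\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sper}{Sper}
\DeclareMathOperator{\Gal}{Gal}

\title[The Risler--Efroymson theorem for $\R_{\exp}$]{The Risler--Efroymson theorem for the real exponential field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{real exponential field, o-minimal structures, definable analytic functions, Noetherian rings, Hilbert's 17th problem, Ax's theorem}
\subjclass[2020]{03C64, 14P15, 14P20, 13F40, 12H05}

\begin{document}

\begin{abstract}
A theorem of Risler and Efroymson states that the Nash functions on a Nash submanifold of $\R^n$ form a Noetherian ring. We prove the same statement for the analytic functions that are definable in the real exponential field, in every dimension and without compactness assumption. This ring is moreover regular and excellent, and so is the ring of definable analytic germs, in spite of the failure of Weierstrass division. We deduce Artin approximation for germs, a real Nullstellensatz, and a positive solution to Hilbert's 17th problem for these functions.
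\end{abstract}
\maketitle

\section{Introduction}
In \cite{ri} and \cite{ef1}, J.-J. Risler and G. Efroymson established the following finiteness property of Nash functions, that is, of semialgebraic analytic functions (see also \cite[Chapter 8]{bcr}).

\begin{thm}\label{thm_nash}
The ring of Nash functions on a Nash submanifold of $\R^n$ is Noetherian.
\end{thm}

Nash functions thus retain the good algebraic behavior of polynomials while satisfying the implicit function theorem. They also obey the real Nullstellensatz, and the nonnegative ones are sums of squares of quotients of Nash functions \cite{mo,bcr}. By contrast, the ring of all analytic functions on $\R$ is not Noetherian.

The purpose of this article is to extend these results to the real exponential field $\R_{\exp}=(\R,+,\cdot,\exp)$, which is o-minimal by Wilkie's theorem \cite{wi}. We show that the definable analytic functions on a connected definable analytic submanifold of $\R^n$ form a Noetherian ring, which is regular and excellent, and in which membership in an ideal can be tested on Taylor series (Theorem \ref{thm_main}). The same holds for germs (Theorem \ref{thm_germs}). We then solve Hilbert's 17th problem for this ring and prove the corresponding Positivstellensatz and real Nullstellensatz (Corollary \ref{cor_17}).

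These questions were investigated in the o-minimal setting by M. Fujita and M. Shiota \cite{fs}. Their results concern manifolds of dimension at most three, and in dimension three they prove Noetherianity for the globally subanalytic structure. In arbitrary dimension, Tougeron's work \cite{to} yields that decreasing sequences of \emph{zero sets} of definable analytic functions are stationary (see \cite[Remark 1.4]{ka}), but this does not control the ideals. To the best of our knowledge, the Noetherianity problem for $\R_{\exp}$ in arbitrary dimension was open even for germs.

The first obstacle is the lack of Weierstrass division. The remainder of the division of $e^y$ by $y^2+x^2$ is $\cos x+y\,\frac{\sin x}{x}$, which is not definable in $\R_{\exp}$ near the origin \cite{bi}. The usual induction on the number of variables, which is available when the restricted sine is present \cite{vdd} or for definable holomorphic germs \cite{ps}, therefore breaks down. The same obstacle is met in quasianalytic Denjoy--Carleman classes (see \cite{th}, and \cite{bk} for recent progress). The second obstacle is that the proof of Theorem \ref{thm_nash} rests on the fact that every Nash germ is a coordinate of a nonsingular solution of a polynomial system. The exponential analogue of this fact holds only at generic points \cite{jw}. It already fails for $(e^x-1)/x$ at the origin \cite{jkls}.

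Our proof has two ingredients, both based on Ax's transcendence theorem \cite{ax}. We show in Section \ref{sect_flat} that convergent power series are flat over the ring of entire quotients of exponential polynomials by products of rational linear forms. This provides a model ring which is excellent. We show in Section \ref{sect_hull} that the auxiliary functions needed to define a given analytic function implicitly, which at first exist only on some open subset, can be chosen integral over the ring of global analytic functions. They can then be substituted into the elements of the model ring, and Galois theory brings us back to single-valued definable functions. The method is specific to the exponential function, and we make no claim about arbitrary o-minimal structures.

\section{Setting and known results}

\subsection{Definable analytic functions.}
The word \emph{definable} means definable with parameters in $\R_{\exp}$. A complex-valued function is definable if its real and imaginary parts are. We use freely the basic facts of o-minimal geometry \cite{co}, as well as the analytic cell decomposition theorem for $\R_{\exp}$ \cite{dm}: definable sets can be partitioned into finitely many cells that are connected analytic submanifolds, on which given definable functions are analytic.

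If $M$ is a definable analytic submanifold of $\R^n$, we write $\A(M)$ for the ring of definable analytic functions $M\to\R$. For $a\in M$, we let $\mm_a\subset \A(M)$ be the ideal of the functions that vanish at $a$, and $\Oh_{M,a}$ the ring of real formal power series at $a$ on $M$. Our main result reads as follows.

\begin{thm}\label{thm_main}
Let $M$ be a connected definable analytic submanifold of $\R^n$ of dimension $d$.
\begin{enumerate}[(i)]
\item The ring $\A(M)$ is Noetherian, and its maximal ideals are the $\mm_a$, $a\in M$.
\item If $I$ is an ideal of $\A(M)$ and if $f\in\A(M)$ belongs to $I\Oh_{M,a}$ for every $a\in M$, then $f\in I$.
\item The ring $\A(M)$ is regular and excellent, of dimension $d$. The completion of $\A(M)_{\mm_a}$ is $\Oh_{M,a}$.
\end{enumerate}
\end{thm}

\subsection{Implicit definitions.}
We shall use Wilkie's model completeness theorem through the following consequence, due to Jones and Wilkie \cite{jw}.

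\begin{thm}\label{thm_jw}
Let $f_0,\dots,f_k$ be definable functions on an open set $U\subset\R^n$. There are finitely many connected definable open subsets of $U$, with dense union, on each of which the following holds. There are a definable analytic map $v=(v_1,\dots,v_m)$ and $\Phi_1,\dots,\Phi_{m-n}\in\R[z_1,\dots,z_m,e^{z_1},\dots,e^{z_m}]$ such that $v_i=x_i$ for $i\le n$, each $f_i$ is a component of $v$, and
\[
\Phi_1(v)=\dots=\Phi_{m-n}(v)=0,\qquad \operatorname{rank}\Big(\frac{\pa\Phi_l}{\pa z_i}(v)\Big)=m-n .
\]
\end{thm}

The case of several functions follows from that of one function by intersecting the open sets and juxtaposing the systems.

\subsection{Differential fields.}
We write $\td$ for the transcendence degree over $\C$. Let $F\supset\C$ be a field endowed with finitely many derivations $\pa_j$ whose common kernel is $\C$. Let $v_1,\dots,v_r\in F$ and $u_1,\dots,u_r\in F^*$ satisfy $\pa_ju_i=u_i\,\pa_jv_i$ for all $i,j$.

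\begin{thm}[Ax {\cite[Theorem 3]{ax}}]\label{thm_ax}
If the $v_i$ are $\Q$-linearly independent modulo $\C$, then $\td\C(v,u)\ge r+\operatorname{rank}(\pa_jv_i)$.
\end{thm}

\begin{thm}[Rosenlicht {\cite[Theorem 1 and Proposition 4]{ro}}]\label{thm_ro}
Let $F_0\supset\C$ be a subfield of $F$ which is stable under the $\pa_j$, and let $d:F\to\Omega^1_{F/F_0}$ be the universal derivation.
\begin{enumerate}[(i)]
\item If $F_0(v,u)$ has transcendence degree less than $r$ over $F_0$, then the $r$ forms $dv_i-du_i/u_i$ are linearly dependent over $\C$.
\item If $dh=\sum_l c_l\,dg_l/g_l$, where $h\in F$, $g_l\in F^*$, and the $c_l\in\C$ are $\Q$-linearly independent, then $h$ and the $g_l$ are algebraic over $F_0$.
\end{enumerate}
\end{thm}

\subsection{Excellent rings.}
Our reference is \cite{ma}. Excellent rings are Noetherian by definition, and excellence passes to quotients, localizations and finite algebras. The integral closure of an excellent domain in a finite extension of its fraction field is a finite module. The completion of a normal excellent local ring is a normal domain. We shall also need the Jacobian criterion \cite[Theorem 102]{ma}.

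\begin{thm}\label{thm_mat}
Let $R$ be a regular algebra over a field $k$ of characteristic zero, all of whose maximal ideals have height $n$ and residue field $k$. If there are $k$-derivations $D_1,\dots,D_n$ of $R$ and $x_1,\dots,x_n\in R$ with $D_ix_j=\delta_{ij}$, then $R$ is excellent.
\end{thm}

\begin{rem}\label{rem_noeth}
Let $R$ be a subring of a Noetherian ring $R'$. If $IR'\cap R=I$ for every finitely generated ideal $I$ of $R$, then increasing sequences of such ideals are stationary, so that $R$ is Noetherian. This applies when $R'$ is faithfully flat over $R$.
\end{rem}

\section{Two algebraic lemmas}
The first lemma is a variant of the local criterion of flatness in which the source is not assumed to be Noetherian.

\begin{lem}\label{lem_flat}
Let $B$ be a subring of a Noetherian ring $O$. Assume that for every prime ideal $\QQ$ of $O$, setting $\qq:=\QQ\cap B$, the ideal $\qq B_\qq$ is generated by a finite sequence which is regular both in $B_\qq$ and in $O_\QQ$. Then $O$ is flat over $B$.
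\end{lem}
\begin{proof}
We show that $O_\QQ$ is flat over $B$ by induction on the height of $\QQ$. Let $t_1,\dots,t_c$ be the given sequence. Say that a $B_\qq$-module $N$ is \emph{acyclic} if $\Tor_i^{B_\qq}(N,O_\QQ)=0$ for all $i\ge1$, and that it has \emph{type $j$} if each of its elements is killed by a power of $(t_1,\dots,t_j)$. Every module has type $0$. It is thus enough to check, by downward induction on $j$, that the modules of type $j$ are acyclic.

The residue field of $B_\qq$ is acyclic, as one sees from the Koszul complex of $t_1,\dots,t_c$. A module of type $c$ is a directed union of modules of finite length, hence is acyclic too.

Assume the claim for some $j\ge 1$ and let $N$ have type $j-1$. The kernel and the cokernel of $N\to N[1/t_j]$ have type $j$, so they are acyclic. The local rings of $O_\QQ[1/t_j]$ are of the form $O_{\QQ'}$ with $\QQ'\subsetneq\QQ$. Hence $O_\QQ[1/t_j]$ is flat over $B$, which implies that $N[1/t_j]$ is acyclic. The long exact sequences of $\Tor$ now show first that the image of $N$ in $N[1/t_j]$ is acyclic, and then that $N$ is acyclic.
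\end{proof}

The second lemma is a standard trace argument.

\begin{lem}\label{lem_pure}
Let $T\subset O$ be a local inclusion of normal excellent local $\C$-algebras with residue field $\C$. Assume that $\dim T\le\dim O$ and that $\mm_TO$ is $\mm_O$-primary. Then $IO\cap T=I$ for every ideal $I$ of $T$, and $O\cap\Frac T=T$.
\end{lem}
\begin{proof}
The completions $\widehat T$ and $\widehat O$ are normal domains. As $\widehat O/\mm_T\widehat O$ has finite dimension over $\C$, the ring $\widehat O$ is finite over $\widehat T$. The image of $\widehat T$ in $\widehat O$ therefore has dimension $\dim O\ge\dim\widehat T$, which forces $\widehat T\to\widehat O$ to be injective. Since $\widehat T$ is normal, the trace of the extension of fraction fields, divided by the degree, is a $\widehat T$-linear retraction $\widehat O\to\widehat T$. Hence $IO\cap T\subset I\widehat T\cap T=I$. Finally, if $p/q\in O$ with $p,q\in T$, then $p\in qO\cap T=qT$.
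\end{proof}

\section{Entire quotients of exponential polynomials}\label{sect_flat}
Let $z=(z_1,\dots,z_m)$ be the coordinates of $\C^m$ and let $\Lambda:=\Q z_1+\dots+\Q z_m$. For $k\ge1$, set
\[
\PP_k:=\C[z_1,\dots,z_m,e^{\pm z_1/k},\dots,e^{\pm z_m/k}].
\]
The functions $z_i,e^{z_i}$ are algebraically independent. Thus $\PP_k$ is a regular ring of dimension $2m$, which is \'etale over $\PP_1$.

\begin{dfn}
We denote by $B_m$ the ring of those entire functions on $\C^m$ that can be written $p/\pi$, where $p\in\bigcup_k\PP_k$ and $\pi$ is a finite product of nonzero elements of $\Lambda$. We denote by $S_m$ its localization at the ideal of the functions that vanish at the origin.
\end{dfn}

For instance, $B_m$ contains the divided differences of the exponential function with nodes $0,z_1,\dots,z_m$. Entire quotients and ideals of exponential polynomials were studied by analytic methods in \cite{bd,by}. Note that $B_m$ is stable under the $\pa/\pa z_i$ and under the action of $GL_m(\Q)$.

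\begin{lem}\label{lem_B}
\begin{enumerate}[(i)]
\item Restriction to $\{z_1=0\}$ induces an isomorphism $B_m/z_1B_m\simeq B_{m-1}$.
\item Let $\qq$ be a prime ideal of $B_m$ such that $\qq\cap\Lambda=\{0\}$. Set $\pp:=\qq\cap\PP_1$ and $c:=2m-\td\Frac(\PP_1/\pp)$. There are $p_1,\dots,p_c\in\pp$ that generate $\pp(\PP_1)_\pp$ and form a regular sequence of $(B_m)_\qq$ generating its maximal ideal.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Write $z=(z_1,z')$. An element of $B_m$ has the form $b=p/(z_1^s\pi)$, where no factor of $\pi$ is proportional to $z_1$. Then
\[
b(0,z')=\frac{1}{s!\,\pi(0,z')}\,\frac{\pa^sp}{\pa z_1^s}(0,z')
\]
belongs to $B_{m-1}$. The restriction map is clearly onto. If $b(0,z')=0$, then $b/z_1$ is entire and hence lies in $B_m$.

(ii) The regular local ring $(\PP_1)_\pp$ has dimension $c$. Let $p_1,\dots,p_c\in\pp$ be a regular system of parameters. By \'etaleness, it is a regular system of parameters of $(\PP_k)_{\qq\cap\PP_k}$ for every $k$. As the nonzero elements of $\Lambda$ lie outside $\qq$, the ring $(B_m)_\qq$ is the directed union of these local rings. The assertion follows.
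\end{proof}

\begin{pro}\label{pro_model}
The ring $\C\{z\}$ of convergent series is flat over $B_m$, and $S_m$ is an excellent regular local ring of dimension $m$.
\end{pro}
\begin{proof}
We check the hypothesis of Lemma \ref{lem_flat}. Let $\QQ$ be a prime ideal of $\C\{z\}$ and $\qq:=\QQ\cap B_m$. After a rational linear change of coordinates, $\QQ\cap\Lambda$ is spanned by $z_1,\dots,z_r$. By Lemma \ref{lem_B}(i), this sequence is regular in $B_m$, with quotient $B_{m-r}$. It is also regular in $\C\{z\}$, with quotient $\C\{z_{r+1},\dots,z_m\}$. Passing to these quotients, we may assume that $\QQ\cap\Lambda=\{0\}$.

Let $\pp$ and $p_1,\dots,p_c$ be as in Lemma \ref{lem_B}(ii). We must show that this sequence is regular in $\C\{z\}_\QQ$. As this ring is Cohen--Macaulay, it suffices to prove that every prime ideal $\QQ'\subset\QQ$ containing the $p_i$ has height at least $c$. Observe that $\QQ'\cap\PP_1=\pp$, because this prime ideal lies in $\pp$ and contains generators of $\pp(\PP_1)_\pp$.

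Let $X$ be an irreducible representative of the analytic germ defined by $\QQ'$, and let $\xi$ be a regular point of $X$. An entire function belongs to $\QQ'$ if and only if it vanishes on $X$ near $\xi$. In particular, an element of $\Lambda$ which is constant on $X$ near $\xi$ is constant on $X$, hence lies in $\QQ'$ (as $0\in X$), hence is zero. Theorem \ref{thm_ax}, applied to the $z_i$ in the field of meromorphic germs of $X$ at $\xi$, therefore gives
\[
2m-c=\td\Frac(\PP_1/\pp)\ge m+\dim X .
\]
The height $m-\dim X$ of $\QQ'$ is thus at least $c$, which proves flatness.

The local inclusion $S_m\subset\C\{z\}$ is then faithfully flat, so $S_m$ is Noetherian. By Lemma \ref{lem_B}(i), its maximal ideal is generated by the regular sequence $z_1,\dots,z_m$. Hence $S_m$ is regular of dimension $m$, and it is excellent by Theorem \ref{thm_mat}.
\end{proof}

If the ideal $\qq$ of Lemma \ref{lem_B}(ii) consists of functions vanishing at the origin, then $\qq S_m$ has height $c$. Consequently,
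\begin{equation}\label{eq_dim}
\dim S_m/\qq S_m\le m-c=\td\Frac(\PP_1/\pp)-m .
\end{equation}

\section{Global auxiliary functions}\label{sect_hull}
In this section, $U$ is a nonempty connected definable open subset of $\R^n$. We denote by $H$ the ring of \emph{all} the real analytic functions $U\to\C$, by $K$ its fraction field, and by $\Kb$ an algebraic closure of $K$. Since the rings of analytic germs are integrally closed, so is $H$.

By an \emph{extension} we mean an algebraically closed field $F\supset K$, endowed with derivations $\pa_1,\dots,\pa_n$ that extend the partial derivatives and have common kernel $\C$. We write $\pa=(\pa_1,\dots,\pa_n)$. The field $\Kb$ is an extension in a unique way, and every $K$-embedding of $\Kb$ into an extension commutes with $\pa$. We set
\[
\Gamma(F):=\{v\in F:\ \pa u=u\,\pa v\ \text{ for some }u\in F^*\}.
\]
This is a $\Q$-vector space. The element $u$ is determined by $v$ up to a factor in $\C^*$, and we denote by $e^v$ any choice of it.

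\begin{dfn}
Let $V$ be a $\Q$-subspace of $\Gamma(F)$ that contains $\C$ and the coordinates $x_1,\dots,x_n$, and such that $\mu(V):=\dim_\Q V/\C$ is finite. We write $L(V)$ for the algebraic closure in $F$ of $\C(v,e^v:v\in V)$. By Theorem \ref{thm_ax},
\begin{equation}\label{eq_ax}
\td L(V)\ge\mu(V)+n .
\end{equation}
We say that $V$ is \emph{tight} if equality holds.
\end{dfn}

We begin with a submodularity argument which is familiar from the theory of predimensions (see for instance \cite{ki}).

\begin{lem}\label{lem_inter}
If $V$ and $W$ are tight, then so is $V\cap W$, and $L(V\cap W)=L(V)\cap L(W)$.
\end{lem}
\begin{proof}
Applying \eqref{eq_ax} to $V+W$ and to $V\cap W$, we get
\begin{align*}
\td\big(L(V)\cap L(W)\big)&\le\td L(V)+\td L(W)-\td L(V+W)\\
&\le\mu(V\cap W)+n\le\td L(V\cap W).
\end{align*}
As $L(V\cap W)$ is an algebraically closed subfield of $L(V)\cap L(W)$, the two fields coincide and all these inequalities are equalities.
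\end{proof}

\begin{lem}\label{lem_periods}
Let $h\in\Kb$ and $g_1,\dots,g_s\in\Kb^*$ satisfy $\pa h=\sum_lc_l\,\pa g_l/g_l$, where the $c_l\in\C$ are $\Q$-linearly independent. For each $l$, there is $w_l\in\Kb$, integral over $H$, such that $\pa w_l=\pa g_l/g_l$. In particular, every element of $\Gamma(\Kb)$ is integral over $H$.
\end{lem}
\begin{proof}
Write $K(h,g_1,\dots,g_s)=K(\theta)$ with $\theta$ integral over $H$, and let $P\in H[Y]$ be the minimal polynomial of $\theta$. Choose a nonzero multiple $\Delta\in H$ of its discriminant such that $h$, the $g_l$ and the $1/g_l$ lie in $H[1/\Delta][\theta]$, a ring which is stable under $\pa$. The relations $g_l\cdot(1/g_l)=1$ and $\pa h=\sum c_l\,\pa g_l/g_l$ are polynomial identities modulo $P$ that involve finitely many elements of $H$. These elements extend holomorphically to a connected open neighborhood $W$ of $U$ in $\C^n$. Thus $h$ and the $g_l$ define holomorphic functions on the finite unramified covering
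\[
X^\circ:=\{(x,y)\in W\times\C:\ P(x,y)=0,\ \Delta(x)\ne0\}
\]
of $W\setminus\{\Delta=0\}$. The $g_l$ have no zeros there, and $dh=\sum c_l\,dg_l/g_l$ as holomorphic forms on $X^\circ$.

The integral of $dg_l/g_l$ along a loop of $X^\circ$ is $2\pi i\,n_l$ with $n_l\in\Z$, and the last identity gives $\sum c_ln_l=0$. All the $n_l$ therefore vanish. Fix $l$. We obtain $g_l=\exp w$ with $w$ holomorphic on $X^\circ$.

Let $X$ be the normalization of the hypersurface $\{P=0\}$ of $W\times\C$. It is finite over $W$, it contains $X^\circ$ as the complement of a nowhere dense analytic subset, and $g_l$ is meromorphic on $X$. Since $dg_l/g_l$ has no periods, $g_l$ has order zero along every divisor. By normality, $g_l$ is holomorphic and without zeros on $X$. By normality again, every connected open subset of $X$ meets $X^\circ$ in a connected set. Hence $w$ differs from local logarithms of $g_l$ by constants, and extends holomorphically to $X$.

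For $\Delta(x)\neq0$, let $y_1,y_2,\dots$ be the roots of $P(x,\cdot)$ and consider
\[
Q(x,Y):=\prod_j\big(Y-w(x,y_j)\big),\qquad R(x,Y):=\sum_jw(x,y_j)\,\frac{P(x,Y)}{Y-y_j}.
\]
The coefficients of these polynomials are holomorphic off $\{\Delta=0\}$ and locally bounded on $W$, so they extend holomorphically to $W$. On $X^\circ$ we have $w=R/P'$, where $P'=\pa P/\pa Y$, as well as $Q(x,w)=0$ and $dw=dg_l/g_l$. A polynomial in $Y$ with holomorphic coefficients that vanishes on $X^\circ$ is divisible by $P$. Therefore $w_l:=R(\theta)/P'(\theta)\in K(\theta)$ satisfies $Q(w_l)=0$ and $\pa w_l=\pa g_l/g_l$.

For the last assertion, take $s=1$, $c_1=1$, $h=v$ and $g_1=e^v$. Then $v-w_1$ is a constant.
\end{proof}

\begin{lem}\label{lem_descent}
Let $F\supset\Kb$ be an extension and let $V\subset\Gamma(F)$ be tight. Then $V_0:=V\cap\Gamma(\Kb)$ is tight and $L(V_0)=L(V)\cap\Kb$.
\end{lem}
\begin{proof}
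Let $v_1,\dots,v_r\in V$ induce a basis of $V/V_0$, and set $u_i:=e^{v_i}$. We claim that $\Kb(v,u)$ has transcendence degree at least $r$ over $\Kb$.

Otherwise, Theorem \ref{thm_ro}(i) gives $\sum a_i(dv_i-du_i/u_i)=0$ in $\Omega^1_{F/\Kb}$, with $a_i\in\C$ not all zero. Let $c_1,\dots,c_s$ be a basis of the additive group generated by the $a_i$, and write $a_i=\sum_ln_{il}c_l$ with $n_{il}\in\Z$. Set
\[
w_l:=\sum_in_{il}v_i,\qquad g_l:=\prod_iu_i^{n_{il}},\qquad h:=\sum_lc_lw_l .
\]
Then $dh=\sum c_l\,dg_l/g_l$, so that $h$ and the $g_l$ belong to $\Kb$ by Theorem \ref{thm_ro}(ii). Moreover $\pa w_l=\pa g_l/g_l$. By Lemma \ref{lem_periods}, $w_l$ differs by a constant from an element of $\Kb$. Hence $w_l\in V_0$ for all $l$. This means that all the $n_{il}$ vanish, a contradiction.

Let $L_1:=L(V)\cap\Kb$, which contains $L(V_0)$. By the claim, $L(V)$ has transcendence degree at least $r$ over $L_1$. Therefore
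\[
\td L_1\le\mu(V)+n-r=\mu(V_0)+n\le\td L(V_0),
\]
and both assertions follow.
\end{proof}

\begin{pro}\label{pro_hull}
Given $f_0,\dots,f_k\in\A(U)$, there is a tight space $V\subset\Gamma(\Kb)$ such that the field $L:=L(V)$ has the following properties.
\begin{enumerate}[(i)]
\item It contains $f_0,\dots,f_k$.
\item It is stable under $\Gal(\Kb/K)$.
\item Every element of $H\cap L$ is definable.
\end{enumerate}
\end{pro}
\begin{proof}
Let $U_1,\dots,U_s$ be the open sets provided by Theorem \ref{thm_jw}. Let $F_j$ be an algebraic closure of the fraction field of the ring of real analytic functions $U_j\to\C$. Restriction to $U_j$ makes $F_j$ an extension. We fix a $K$-embedding of $\Kb$ in each $F_j$.

\step{1} We construct a tight space in each $\Gamma(F_j)$.

Let $v=(v_1,\dots,v_m)$ and the $\Phi_l$ be the data attached to $U_j$. Set $u_i:=\exp\circ\, v_i$ and $V_j:=\C+\sum\Q v_i$. The module of K\"ahler differentials of $\C(v,u)$ over $\C$ is spanned by the $dv_i$ and the forms $\omega_i:=du_i/u_i-dv_i$. If $\sum n_iv_i\in\C$ with $n_i\in\Z$, then $\sum n_i\omega_i=0$. So the $\omega_i$ span a space of dimension at most $\mu(V_j)$. Modulo this space, the equations $\Phi_l(v)=0$ give the $m-n$ independent relations $\sum_i\frac{\pa\Phi_l}{\pa z_i}(v)\,dv_i=0$. Hence $\td\C(v,u)\le\mu(V_j)+n$, and $V_j$ is tight.

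\step{2} We define $V$ and check (i) and (ii).

Consider the family of all the tight spaces $V'\subset\Gamma(\Kb)$ for which $L(V')$ contains $f_0,\dots,f_k$. By Lemma \ref{lem_descent}, each $V_j\cap\Gamma(\Kb)$ belongs to this family. By Lemma \ref{lem_inter}, the family is stable under finite intersections. A member $V$ with $\mu(V)$ minimal is thus contained in all the others. The group $\Gal(\Kb/K)$ commutes with $\pa$ and fixes the $f_i$ and the coordinates, so it permutes the members of the family. It therefore preserves $V$ and $L(V)$.

\step{3} We check (iii).

Let $h\in H\cap L$ and fix $j$. Since $V\subset V_j$, we have $h\in L(V_j)$. Hence $h|_{U_j}$ is a root of a nonzero polynomial whose coefficients are definable analytic functions on $U_j$. Outside the zero set of the leading coefficient, the roots of this polynomial form a definable subset of $U_j\times\C$ with finite fibers. Above each open cell of a suitable cell decomposition, this set is a finite disjoint union of graphs of continuous definable functions. Being continuous, $h$ coincides with one of them on this cell. So $h$ is definable on a dense definable subset of $U$, and by continuity on $U$.
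\end{proof}

\section{Noetherianity}

\subsection{The case of an open set.}
We keep the notation of Section \ref{sect_hull}. The following proposition takes the place of Weierstrass division.

\begin{pro}\label{pro_division}
Let $a\in U$ and $f_0,\dots,f_k\in\A(U)$. If $f_0\in(f_1,\dots,f_k)\Oh_{U,a}$, then there are $g_0,\dots,g_k\in\A(U)$ such that $g_0(a)\ne0$ and $g_0f_0=\sum_{i\ge1}g_if_i$.
\end{pro}
\begin{proof}
Let $V$ and $L$ be given by Proposition \ref{pro_hull}, and let $v_1,\dots,v_m\in V$ induce a basis of $V/\C$. Let $E\subset\Kb$ be a finite Galois extension of $K$ containing the $v_i$, with group $G$, and let $\Ht$ be the integral closure of $H$ in $E$. By Lemma \ref{lem_periods}, the $v_i$ belong to $\Ht$.

The ring $H$ embeds in $\OO_a:=\C\{x-a\}$. Choose a compositum of $E$ and $\Frac\OO_a$ over $K$, and let $O$ be the integral closure of $\OO_a$ in it. This is a domain which is finite over the Henselian ring $\OO_a$. It is hence a normal excellent local ring of dimension $n$ with residue field $\C$, and it contains $\Ht$. Let $\chi:O\to\C$ be the residue map, so that $\chi(h)=h(a)$ for $h\in H$. Subtracting constants, we may assume that $\chi(v_i)=0$ for all $i$. Since formal series are faithfully flat over convergent series, the hypothesis gives
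\begin{equation}\label{eq_inO}
f_0\in(f_1,\dots,f_k)\,O .
\end{equation}

\step{1} We substitute $v=(v_1,\dots,v_m)$ into the elements of $B_m$.

Let $P_j\in H[Y]$ be the minimal polynomial of $v_j$. For an entire function $b$ on $\C^m$, consider the interpolation polynomial
\[
r_b(x,Y):=\frac1{(2\pi i)^m}\oint b(\zeta)\prod_{j=1}^m\frac{P_j(x,\zeta_j)-P_j(x,Y_j)}{(\zeta_j-Y_j)\,P_j(x,\zeta_j)}\,d\zeta_1\cdots d\zeta_m ,
\]
where $\zeta_j$ runs over a circle enclosing the roots of $P_j(x,\cdot)$. The circles may be chosen locally independent of $x$, so $r_b\in H[Y_1,\dots,Y_m]$. By Cauchy's formula, $r_b(x,y)=b(y)$ whenever $P_j(x,y_j)=0$ for all $j$. We set $b(v):=r_b(v)\in\Ht$. As $P_j(a,0)=\chi(P_j(v_j))=0$, we have
\begin{equation}\label{eq_chi}
\chi(b(v))=r_b(a,0)=b(0).
\end{equation}

The field $E$ embeds over $K$ in the field of meromorphic functions on a small ball of $U$, on which the minimal polynomial of a primitive element has simple roots. There the $v_j$ become analytic functions and $b(v)$ becomes the composite $b\circ v$. It follows that $b\mapsto b(v)$ is a ring homomorphism and that, for $\ell\in\Lambda$, it sends $e^\ell$ to a choice of $e^{\ell(v)}$. Moreover $\ell(v)\neq0$ if $\ell\ne0$. Hence the image $B(v)$ of $B_m$ lies in $\Ht\cap L$, and the kernel $\qq$ of $B_m\to B(v)$ is a prime ideal with $\qq\cap\Lambda=\{0\}$.

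\step{2} We solve the equation in $\Ht\cap L$.

By \eqref{eq_chi}, the localization $D$ of $B(v)$ at $B(v)\cap\ker\chi$ is isomorphic to $S_m/\qq S_m$. By Proposition \ref{pro_model}, it is excellent. By \eqref{eq_dim} and the tightness of $V$,
\[
\dim D\le\td\C(v,e^v)-m=n .
\]
The $f_i$ belong to $L$, so the subfield $E':=(\Frac D)(f_0,\dots,f_k)$ of $E\cap L$ is a finite extension of $\Frac D$. Let $R$ be the integral closure of $B(v)$ in $E'$. Then $R\subset\Ht\cap L$. Let $T\subset O$ be the localization of $R$ at $R\cap\ker\chi$. It is a localization of the integral closure of $D$ in $E'$. Hence $T$ is a normal excellent local ring of dimension at most $n$, with fraction field $E'$ and residue field $\C$. Its maximal ideal contains the functions $x_i-a_i$, because they belong to $V\subset B(v)$, and these generate an $\mm_O$-primary ideal of $O$.

Lemma \ref{lem_pure} thus applies. It shows first that the $f_i$ lie in $O\cap E'=T$, and then, by \eqref{eq_inO}, that $f_0\in(f_1,\dots,f_k)T$. Clearing denominators, we see that $\chi$ does not vanish identically on the ideal
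\[
J:=\big\{g\in\Ht\cap L:\ gf_0\in(f_1,\dots,f_k)(\Ht\cap L)\big\}.
\]

\step{3} We return to $\A(U)$.

By Proposition \ref{pro_hull}(ii), the group $G$ preserves the ring $\Ht\cap L$ and its ideal $J$. The subring of invariants is $H\cap L$. None of the finitely many linear forms $\chi\circ\sigma$, $\sigma\in G$, vanishes identically on the $\C$-vector space $J$. So there is $g\in J$ at which none of them vanishes. Then $g_0:=\prod_{\sigma\in G}\sigma(g)$ belongs to $J\cap H$ and $g_0(a)\ne0$. After multiplying by a constant, $g_0(a)=1$.

Write $g_0f_0=\sum_{i\geq1}g_if_i$ with $g_i\in\Ht\cap L$. Averaging over $G$, we may take all the $g_i$ in $H\cap L$. They are then definable, by Proposition \ref{pro_hull}(iii). It remains to take real parts.
\end{proof}

The next lemma uses the generic constancy of the diagram of initial exponents, in the manner of Bierstone and Milman \cite{bm}.

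\begin{lem}\label{lem_uniform}
Every ideal $I$ of $\A(U)$ contains a finitely generated ideal $J$ such that $I\subset J\Oh_{U,a}$ for all $a\in U$.
\end{lem}
\begin{proof}
We prove by induction on $\dim X$ that, for every definable set $X\subset U$, there is such a $J$ that works for all $a\in X$. The empty set is trivial, and we may assume that $X$ is an analytic cell. Then $R:=\A(X)$ is a domain. For $f\in I$, set
\[
\tau f:=\sum_{\alpha\in\N^n}\frac{(\pa^\alpha f)|_X}{\alpha!}\,t^\alpha\in R[[t]],
\]
and let $\mathfrak a$ be the ideal generated by these series. If $\mathfrak a=0$, take $J=0$.

Otherwise, order $\N^n$ first by $|\alpha|$ and then lexicographically, and let $\nu(G)$ be the least exponent occurring in a nonzero series $G$. By Dickson's lemma, there are nonzero $G_1,\dots,G_s\in\mathfrak a$ such that $\nu(G)\in\bigcup_i(\nu(G_i)+\N^n)$ for every nonzero $G\in\mathfrak a$. Let $c\in R\setminus\{0\}$ be the product of their initial coefficients. Let $J$ be generated by finitely many elements of $I$ whose images under $\tau$ generate an ideal containing the $G_i$.

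The initial term of a nonzero element of $\mathfrak a[1/c]$ can be cancelled by subtracting some $\rho\,t^\beta G_i$ with $\rho\in R[1/c]$, and the result remains in $\mathfrak a[1/c]$. Iterating, we obtain for every $f\in I$ and every $N$ a congruence $\tau f\equiv\sum Q_iG_i$ modulo $(t)^N$, with $Q_i\in R[1/c][t]$. Evaluating the coefficients at a point $a\in X$ with $c(a)\ne0$, we get $f\in J\Oh_{U,a}+\mm_a^N\Oh_{U,a}$. By Krull's intersection theorem, $f\in J\Oh_{U,a}$. The zero set of $c$ has smaller dimension than $X$, and is taken care of by the induction hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main} when $M=U$]
Let $I$ be an ideal and let $J$ be given by Lemma \ref{lem_uniform}. If $I$ has no zero in $U$, then neither has $J$, and the sum of the squares of generators of $J$ is a unit. Every proper ideal thus has a zero, which means that the maximal ideals are the $\mm_a$.

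Let now $f\in\A(U)$ belong to $I\Oh_{U,a}=J\Oh_{U,a}$ for all $a$. By Proposition \ref{pro_division}, the ideal $\{g:gf\in J\}$ has no zero, so $f\in J$. This proves (ii). It also proves that $I=J$, whence (i).

By (ii), $\mm_a^N$ consists of the functions that vanish to order at least $N$ at $a$. As $\A(U)$ contains the polynomials, $\A(U)/\mm_a^N\simeq\Oh_{U,a}/\mm_a^N\Oh_{U,a}$. So the completion of $\A(U)_{\mm_a}$ is $\Oh_{U,a}$, and $\A(U)_{\mm_a}$ is regular of dimension $n$. Theorem \ref{thm_mat} shows that $\A(U)$ is excellent.
\end{proof}

\subsection{Submanifolds and germs.}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Let $\rho:U\to M$ be the normal retraction of a connected definable open tubular neighborhood of $M$ \cite[Chapter 6]{co}. It is definable, and it is analytic because $M$ is. The restriction map $\A(U)\to\A(M)$ admits $f\mapsto f\circ\rho$ as a section. Thus $\A(M)$ is a quotient of $\A(U)$, and is Noetherian and excellent. As before, a proper ideal has a zero, which gives (i).

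Under the hypothesis of (ii), the Taylor series of $f\circ\rho$ at each point of $U$ lies in the ideal generated by the $g\circ\rho$, $g\in I$. Hence $f\circ\rho$ lies in the ideal of $\A(U)$ generated by these functions, and restricting to $M$ gives $f\in I$. The description of the completions, and hence regularity and the value of the dimension, follow from (ii) as in the open case.
\end{proof}

\begin{thm}\label{thm_germs}
The ring $\A_n$ of germs at $0\in\R^n$ of definable analytic functions is an excellent Henselian regular local ring with completion $\R[[x]]$. Every solution in $\R[[x]]$ of a finite polynomial system with coefficients in $\A_n$ can be approximated to any order by solutions in $\A_n$.
\end{thm}
\begin{proof}
Proposition \ref{pro_division}, applied to small balls, gives $I\,\R[[x]]\cap\A_n=I$ for every finitely generated ideal $I$. So $\A_n$ is Noetherian by Remark \ref{rem_noeth}, its maximal ideal is $(x_1,\dots,x_n)$, and its completion is $\R[[x]]$. It is excellent by Theorem \ref{thm_mat} and Henselian by the implicit function theorem. The last assertion holds for every excellent Henselian local ring containing $\Q$ \cite{rt}.
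\end{proof}

\begin{cor}
Let $M$ be as in Theorem \ref{thm_main}. If $H^1(M,\Z/2)=0$, then $\A(M)$ is a unique factorization domain. This applies in particular to $\A(\R^n)$.
\end{cor}
\begin{proof}
Let $\pp=(f_1,\dots,f_k)$ be a prime ideal of height one. By regularity, for each $a$ one of the $f_i$ generates $\pp\A(M)_{\mm_a}$. So the germ of $\sum f_i^2$ at $a$ has exactly two analytic square roots, each of which generates $\pp\Oh_{M,a}$. These germs form a double covering of $M$, which is trivial. There is thus an analytic function $g$ on $M$ with $g^2=\sum f_i^2$. It has constant sign on each of the finitely many components of $\{\sum f_i^2\ne0\}$, hence is definable. By Theorem \ref{thm_main}(ii), $\pp=(g)$.
\end{proof}

\section{Sums of squares}
Let $M$ be as in Theorem \ref{thm_main}. We regard $M$ as a subset of the real spectrum $\Sper\A(M)$, for which we refer to \cite[Chapter 7]{bcr}. A closed constructible subset of a real spectrum is a finite union of sets of the form $\{g_1\ge0,\dots,g_r\ge0\}$, and the closure of a constructible set consists of the specializations of its points. We also use the following three theorems, which can be found in \cite[\S VII.6, \S VII.3 and \S VIII.2]{abr} respectively.
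\begin{enumerate}[(a)]
\item In the real spectrum of an excellent ring, the closure of a constructible set is constructible.
\item Let $R$ be an excellent local ring with residue field $\R$. Every point of $\Sper R$ that specializes to the point defined by the residue map extends to a point of $\Sper\widehat R$.
\item A finite system of sign conditions on elements of $\R\{t_1,\dots,t_d\}$ that holds at a point of the real spectrum of this ring holds at some point of every neighborhood of $0$ in $\R^d$.
\end{enumerate}

\begin{thm}\label{thm_al}
Every nonempty constructible subset of $\Sper\A(M)$ contains a point of $M$.
\end{thm}
\begin{proof}
We first treat a set $\{g_1\ge0,\dots,g_r\ge0\}$. For this we substitute a definable map into Nash functions obtained by approximation, a device which is also used in \cite[Sections 3 and 4]{vv}. Suppose that this set misses $M$. Then $g=(g_1,\dots,g_r)$ maps $M$ into the open semialgebraic set $W:=\R^r\setminus[0,\infty)^r$, on which $\sum y_i\max(-y_i,0)^2<0$. By Efroymson's approximation theorem \cite{ef2,bcr}, a continuous semialgebraic function on $W$ can be approximated by Nash functions within any positive continuous semialgebraic error. There are thus Nash functions $s_i$ on $W$ such that $\sum y_i\,s_i(y)^2<0$. The function $u:=\big(-\sum g_i\cdot(s_i\circ g)^2\big)^{1/2}$ is a unit of $\A(M)$, and
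\[
u^2+\sum g_i\cdot(s_i\circ g)^2=0 .
\]
This identity shows that $\{g_1\ge0,\dots,g_r\ge0\}$ is empty in $\Sper\A(M)$.

Let now $C$ be any nonempty constructible set. By Theorem \ref{thm_main} and (a), its closure is constructible, and so contains a point $a\in M$ by the first part. Choose $\beta\in C$ specializing to $a$. By (b) and Theorem \ref{thm_main}(iii), $\beta$ extends to a point of $\Sper\Oh_{M,a}$. Restrict this point to the subring of convergent series. By (c), the finitely many functions that describe $C$ have the same signs at $\beta$ as at some point of $M$. This point belongs to $C$.
\end{proof}

\begin{cor}\label{cor_17}
Let $f\in\A(M)$.
\begin{enumerate}[(i)]
\item Let $g_1,\dots,g_r\in\A(M)$, and let $\Sigma$ be the semiring generated by the $g_i$ and the squares of $\A(M)$. Then $f\ge0$ on $\{a\in M:g_1(a)\ge0,\dots,g_r(a)\ge0\}$ if and only if $pf=f^{2N}+q$ for some $N\in\N$ and $p,q\in\Sigma$.
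\item The function $f$ vanishes on the zero set of an ideal $I$ of $\A(M)$ if and only if $f^{2N}+q\in I$ for some $N\in\N$ and some sum of squares $q$ of $\A(M)$.
\item If $f\ge0$ on $M$, then $f$ is a finite sum of squares in the fraction field of $\A(M)$.
\end{enumerate}
\end{cor}
\begin{proof}
The ``if'' parts are clear. Since $I$ is finitely generated, the conditions on $f$ in (i) and (ii) each say that some constructible set has no point in $M$. By Theorem \ref{thm_al}, this set is empty. The identities then follow from the formal Positivstellensatz, which is valid in every commutative ring \cite[Section 4.4]{bcr}. For (iii), let $f\ne0$ and apply (i) with $r=0$. Then $f^{2N}+q\neq0$, so $p\ne0$ and $f=p\,(f^{2N}+q)/p^2$.
\end{proof}

\end{document}
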